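\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Hom}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[The closure of Sobolev homeomorphisms]{The closure of Sobolev homeomorphisms below the exponent $[n/2]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E35; Secondary 26B10, 57Q37, 74B20}
\keywords{Sobolev homeomorphisms, sign of the Jacobian, Ciarlet--Ne\v cas condition, approximation}

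\begin{document}

\begin{abstract}
Let $n\ge4$ and $1\le p<[n/2]$. We prove that a $W^{1,p}$ mapping of the $n$-dimensional cube into itself, equal to the identity on the boundary, is a strong limit of Sobolev homeomorphisms if and only if it is one-to-one almost everywhere on the set where its Jacobian does not vanish. The mapping may be discontinuous and its Jacobian may be negative. The approximating homeomorphisms coincide with it on most of that set, and they have Sobolev inverses. The characterization is false for $[n/2]<p<n$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The main result}
An orientation preserving diffeomorphism obeys two laws that can be tested on its derivative. The Jacobian is positive, and its integral over a set does not exceed the volume of the image of that set. In nonlinear elasticity these laws say that matter is neither turned inside out nor pushed through itself. Deformations obtained by minimization are only Sobolev mappings, so one needs to know what remains of the two laws, and of injectivity in general, for Sobolev homeomorphisms and their limits.

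Throughout the paper $Q=[0,1]^n$, $J_u=\det Du$, and $[t]$ is the integer part of $t$. Let $\W^p$ be the set of mappings $u\in W^{1,p}(Q,\R^n)$ that take values in $Q$ and whose trace on $\partial Q$ is the identity. Let $\Hom^p\subset\W^p$ consist of the homeomorphisms of $Q$ onto itself. The boundary condition makes them orientation preserving in the topological sense.

The first law is fragile. Goldstein and Haj\l asz \cite{GH1} found a measure preserving homeomorphism of $Q$ that fixes the boundary and whose approximate derivative is a reflection a.e. In \cite{GH2} they showed that a negative Jacobian is compatible with H\"older continuity of every order less than one. With Grochulska \cite{GGH} they prescribed the approximate derivative of a homeomorphism almost at will. Whether the Jacobian of a \emph{Sobolev} homeomorphism can change sign was asked by Haj\l asz; see \cite[Question~3]{GH2}. Hencl and Mal\'y \cite{HM} proved that
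\begin{equation}\label{HM}
J_f\ge0\ \text{ a.e. for every $f\in\Hom^p$, provided $n\le3$ or $p>[n/2]$.}
\end{equation}
For $n\ge4$ and $p<[n/2]$ the sign can change, by the examples of Hencl and Vejnar \cite{HV} and of Campbell, Hencl and Tengvall \cite{CHT}. The Jacobian can even be negative a.e.\ \cite{CDH}. Partial results for $p=[n/2]$, under assumptions on the inverse, are in \cite{GH3}.

The second law is robust. We say that a Sobolev mapping $u$ satisfies the \emph{Ciarlet--Ne\v cas condition} if
\begin{equation}\label{CN}\tag{CN}
\text{$u$ is injective on $\{J_u\ne0\}\setminus S$ for some set $S$ of measure zero.}
\end{equation}
For $u\in\W^p$ the area formula \cite{Haj} shows that this is equivalent to the inequality $\int_Q|J_u|\le|u(Q)|$, where $u(Q)$ means the image of the set of points of approximate differentiability. Ciarlet and Ne\v cas \cite{CN} introduced this inequality, for mappings with positive Jacobian, as a substitute for injectivity. It is easy to see that \eqref{CN} passes to strong limits.

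The examples in \cite{HV,CHT,CDH} are particular mappings, and they do not tell us which restrictions are left when $p<[n/2]$. This leads to three questions.

\smallskip\noindent
{\sc Question 1.} \emph{Which mappings belong to the closure of $\Hom^p$ in $W^{1,p}$?}

\smallskip\noindent
{\sc Question 2.} \emph{Which mappings coincide with a Sobolev homeomorphism outside a set of arbitrarily small measure?}

\smallskip\noindent
{\sc Question 3.} \emph{Can the Jacobian of a Sobolev homeomorphism change sign if the inverse is a Sobolev mapping too?}

\smallskip
In the plane, limits of Sobolev homeomorphisms were characterized by Iwaniec and Onninen \cite{IO} and by De Philippis and Pratelli \cite{DP}. The answers are topological: monotonicity in \cite{IO}, and a no-crossing condition for the images of grids in \cite{DP}. In higher dimensions necessary conditions are known for $p>[n/2]$. In that range weak limits of orientation preserving homeomorphisms have nonnegative Jacobian \cite{HO}, and they are injective a.e.\ if the Jacobian is positive \cite{BHZ,CDoH}. We know of no published characterization in any dimension $n\ge3$.

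We answer Question~1 in the whole range in which the examples of \cite{CHT} exist. No topological condition appears in the answer.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and $1\le p<[n/2]$. A mapping $u\in\W^p$ belongs to the closure of $\Hom^p$ in the norm of $W^{1,p}$ if and only if it satisfies \eqref{CN}.
\end{theorem}

In particular, a continuous functional on $W^{1,p}$ has the same infimum over $\Hom^p$ as over the mappings in $\W^p$ that satisfy \eqref{CN}. Sufficiency of \eqref{CN} follows from a more precise statement, which applies to every $u\in\W^p$.

\begin{theorem}\label{thm:general}
Let $n\ge4$, $1\le p<[n/2]$ and $u\in\W^p$. Let $E\subset Q$ be a measurable set such that $u$ is injective on $E_1=E\cap\{J_u\ne0\}$. Then for every $\eps>0$ there is $f\in\Hom^p$ such that
\begin{itemize}
\item[(a)] $\displaystyle\int_Q|f-u|^p+\int_E|Df-Du|^p<\eps$,
\item[(b)] $\displaystyle\int_{Q\setminus E}|Df|^p\le c(n,p)\int_{Q\setminus E}|Du|^p+\eps$,
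\item[(c)] $|\{x\in E_1:\ f(x)\ne u(x)\}|<\eps$,
\item[(d)] $f$ and $f^{-1}$ belong to $W^{1,q}$ for every $q<[n/2]$, and both map sets of measure zero to sets of measure zero.
\end{itemize}
\end{theorem}

The next corollary answers Questions~2 and~3 for mappings with nonvanishing Jacobian. It applies, for instance, to the homeomorphisms of \cite{GH1,GH2}.

\begin{corollary}\label{cor:lusin}
Let $n\ge4$ and $\eps>0$. Let $\Phi:Q\to Q$ be measurable, injective and approximately differentiable a.e., with nonzero approximate Jacobian a.e. Then $\Phi$ coincides outside a set of measure less than $\eps$ with a homeomorphism $f$ of $Q$ such that $f|_{\partial Q}=\id$ and $f,f^{-1}\in W^{1,q}$ for all $q<[n/2]$.

Consequently, if $T:Q\to GL(n)$ is measurable and $\int_Q|\det T|=1$, then there is such a homeomorphism with $Df=T$ outside a set of measure less than $\eps$.
\end{corollary}

Taking $\det T=1$ on one half of the cube and $\det T=-1$ on the other, we obtain a homeomorphism whose Jacobian changes sign and which lies, together with its inverse, in $W^{1,q}$ for all $q<[n/2]$. This strengthens the main theorem of \cite{CHT}, and our proof does not use that theorem. By \eqref{HM}, neither $f$ nor $f^{-1}$ can lie in $W^{1,q}$ with $q>[n/2]$.

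\begin{corollary}\label{cor:other}
Let $n\ge4$ and $1\le p<[n/2]$.
\begin{itemize}
\item[(a)] If $\Omega\subset\R^n$ is a bounded Lipschitz domain, then $u\in W^{1,p}(\Omega,\R^n)$ is a limit in $W^{1,p}(\Omega,\R^n)$ of orientation preserving Sobolev homeomorphisms of $\R^n$ if and only if it satisfies \eqref{CN}.
\item[(b)] If $m<n$, then topological embeddings are dense in $W^{1,p}((0,1)^m,\R^n)$.
\item[(c)] If $p>1$, then every $u\in\W^p$ is a weak limit of a sequence in $\Hom^p$.
\end{itemize}
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} is false for $[n/2]<p<n$, and for all $1\le p<n$ if $n=2,3$. Let $Q_0$ be the cube concentric with $Q$ and half its size, and let $u$ map $Q_0$ onto $Q$ by an orientation reversing similarity. Extend the boundary values on $\partial Q_0$ and the identity on $\partial Q$ to a Lipschitz mapping of $Q\setminus Q_0$ into $Q$. On $Q\setminus Q_0$ let $u$ be this extension followed by the radial projection onto $\partial Q$ from an interior point. By Fubini's theorem, $u\in\W^p$ for almost every choice of the point, as in \cite{HKL}. Since $J_u=0$ outside $Q_0$, condition \eqref{CN} holds. But $J_u<0$ in $Q_0$, and the inequality \eqref{HM} passes to strong limits.

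We do not treat the exponent $p=[n/2]$. The construction gives no bound for the norm of $f^{-1}$ and no modulus of continuity for $f$.
\end{remark}

\subsection{How to prove the main result}
The core of the paper is the following statement about piecewise affine mappings. All cubes are closed and have edges parallel to the axes.

\begin{proposition}\label{prop:main}
Let $n\ge4$ and $1\le p<[n/2]$. Let $g:Q\to Q$ be piecewise affine and equal to the identity on $\partial Q$. Let $L\subset\inter Q$ be a finite union of pairwise disjoint cubes with dyadic vertices. Assume that $g$ is affine on each of these cubes, $g$ is injective on $L$, and $g(L)\subset\inter Q$.

Then for every measurable $E\subset Q$ and every $\eps>0$ there are a compact set $K\subset L$ and a homeomorphism $f\in\Hom^p$ such that
\begin{itemize}
\item[(a)] $|L\setminus K|<\eps$, $f=g$ on $K$, and $\|f-g\|_{L^p}<\eps$,
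\item[(b)] for $A=E$ and for $A=Q\setminus E$,
$$\int_{A\setminus K}|Df|^p\le c(n,p)\int_{A\setminus L}|Dg|^p+\eps,$$
\item[(c)] $f$ is locally bi-Lipschitz on $Q\setminus K$, and $f,f^{-1}\in W^{1,q}$ for all $q<[n/2]$.
\end{itemize}
\end{proposition}

The mapping $g$ may reverse orientation on some cubes of $L$, and $g(Q\setminus L)$ may overlap $g(L)$.

To deduce Theorem~\ref{thm:general}, we approximate $u$ by a mapping $g$ of this kind, with $L$ covering most of $E$. On $E_1$ this uses the injectivity of $u$. Where $J_u=0$, the mapping is close to affine mappings into hyperplanes. We put the hyperplanes in general position, discard their intersections, and thicken what is left.

\subsection{How to prove Proposition~\ref{prop:main}}
Put $k=[n/2]-1$, so that
\begin{equation}\label{k}
2k+2\le n\qquad\text{and}\qquad p<k+1.
\end{equation}
We take for $K$ a Cantor set that fills most of $L$, triangulate $Q\setminus K$ in the manner of Whitney, and denote by $X$ the $k$-dimensional skeleton. Each inequality in \eqref{k} is used once.

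The first inequality says that $k$-dimensional polyhedra can be embedded in $\R^n$ by small perturbations, and that all their embeddings are equivalent. It allows us to build a homeomorphism $\varphi$ that equals $g$ on $K$ and nearly equals $g$ on $X$. Away from $X$ we have no control of $D\varphi$.

The second inequality says that the radial retraction onto $X$ belongs to $W^{1,p}$. We approximate this retraction by a homeomorphism $h$. Up to a small error, the energy of $\varphi\circ h$ depends only on $\varphi|_X$. A second homeomorphism of the same kind, acting in the target and squeezing it towards a polyhedron disjoint from the image of $X$, takes care of the inverse.

Several ingredients come from earlier work. Prescribing a homeomorphism on a Cantor set of positive measure and exchanging boxes in its complement is the method of \cite{GH1,GH2}. In \cite{HV,CHT} a homeomorphism that agrees with a reflection on a set of low dimension is composed with a squeezing and a stretching, and our formula for $f$ has the same shape. Retraction onto a skeleton is a standard tool for Sobolev mappings between manifolds \cite{White,Bethuel,HL}. The equivalence of embeddings for $2k+2\le n$ goes back to Gugenheim \cite{Gug}; see also \cite{BK}. What is new is the separation of the topological and the analytic parts. The squeezing is chosen after $\varphi$, so no estimate for $\varphi$ is ever needed.

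\subsection{Structure of the paper}
Section~\ref{aux} contains three lemmata from piecewise linear topology and two analytic ones. Proposition~\ref{prop:main} is proved in Section~\ref{sec:prop}. The theorems and their corollaries are proved in Section~\ref{sec:thm}.

\section{Auxiliary lemmata}\label{aux}

From now on $n\ge4$ and $k=[n/2]-1$. We write PL for piecewise linear and use only basic facts about triangulations, for which see \cite{RS}. A subcomplex is \emph{full} if it contains every simplex whose vertices all belong to it. Matrices carry the operator norm.

\begin{lemma}\label{gp}
Let $P$ be a simplicial complex of dimension at most $k$ and let $P_0$ be a full subcomplex. Call the vertices outside $P_0$ free. Let $e:P\to\R^n$ be affine on simplices and injective on $P_0$. Assume that the image of a free vertex never lies in the affine span of the images of $2k+1$ or fewer other vertices. Then $e$ is injective.
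\end{lemma}

\begin{proof}
Let $t_v$ denote the barycentric coordinates. If $e(x)=e(y)$, then
$$\sum_v\big(t_v(x)-t_v(y)\big)e(v)=0.$$
The coefficients add up to zero and at most $2k+2$ of them are nonzero. By assumption, those of the free vertices vanish. If $x\ne y$, then the vertices of $P_0$ carry the same positive total weight in $x$ and in $y$. Normalizing these weights and using fullness, we obtain two different points of $P_0$ with the same image. This is impossible.
\end{proof}

\begin{lemma}\label{unknot}
Let $B\subset\R^n$ be a convex $n$-dimensional polytope and let $P$ be a compact polyhedron of dimension at most $k$. Let $e_0,e_1:P\to B$ be PL embeddings such that $e_0^{-1}(\partial B)=e_1^{-1}(\partial B)=P_0$ and $e_0=e_1$ on $P_0$. Then there is a PL homeomorphism $\Psi$ of $B$, equal to the identity on $\partial B$, such that $\Psi\circ e_0=e_1$.
\end{lemma}

\begin{proof}
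Triangulate $P$ so that $e_0,e_1$ are affine on simplices and $P_0$ is a full subcomplex. Consider all mappings that are affine on simplices, agree with $e_0$ on $P_0$, and send the $m$ free vertices into $\inter B$. They are parametrized by the convex open set $(\inter B)^m$, and each of them sends $P\setminus P_0$ into $\inter B$.

The mappings that violate the assumption of Lemma~\ref{gp} form a semialgebraic set of codimension at least $n-2k\ge2$. The closure of this set has the same dimension, so it does not disconnect $(\inter B)^m$. Hence the set $\mathcal E$ of embeddings has a dense connected subset, and is connected.

It remains to find $\Psi$ for a given $e\in\mathcal E$ and all $e'\in\mathcal E$ close to it. Triangulate $B$ so that the image under $e$ of every simplex of $P$ is a subcomplex. Move each vertex $z\in e(P)$ to $e'(e^{-1}(z))$, keep the other vertices fixed, and extend affinely over the simplices. The resulting mapping $\Psi$ fixes $\partial B$ and satisfies $\Psi\circ e=e'$. If $e'$ is close to $e$, then $\Lip(\Psi-\id)<1$, so $\Psi$ is a homeomorphism of $B$.
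\end{proof}

A \emph{box} is a product of $n$ nondegenerate compact intervals. For a box $U$ we denote by $tU$ its image under the homothety of ratio $t$ about its center. The \emph{gauge} of $U$ is the PL function that equals $t$ on $\partial(tU)$.

Let $X$ be a set that is a polyhedron near $\partial U$. We call $U$ \emph{transversal} to $X$ if, for all $t>1$ close to $1$, there is a PL homeomorphism of $tU\setminus\inter U$ onto $\partial U\times[1,t]$ that sends $x\in\partial U$ to $(x,1)$ and carries the part of $X$ in this shell onto $(X\cap\partial U)\times[1,t]$. In that case $\dim(X\cap\partial U)<\dim X$.

Every box becomes transversal after an arbitrarily small enlargement. Indeed, triangulate a neighborhood of $\partial U$ so that $X$ is a subcomplex and the gauge is affine on simplices. Then $tU$ is transversal whenever $t$ is close to $1$ and $\partial(tU)$ contains no vertex.

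\begin{lemma}\label{boxes}
Let $B,B'\subset\R^n$ be convex $n$-dimensional polytopes and let $U_1,\dots,U_m$ be disjoint boxes in $\inter B$. Let $P\subset B\setminus\bigcup_i\inter U_i$ be a compact polyhedron of dimension at most $k$ to which all the boxes are transversal. Let
$$e:\partial B\cup P\cup\bigcup_iU_i\to B'$$
be a PL embedding with $e(\partial B)=\partial B'$. Assume that in a neighborhood of each $U_i$ it is the restriction of an invertible affine mapping $g_i$.

Then there is a PL homeomorphism $\varphi:B\to B'$ such that $\varphi=e$ on $\partial B\cup P$ and $\varphi(U_i)=g_i(U_i)$ for every $i$.
\end{lemma}

Note that nothing is assumed about the signs of the determinants of the $g_i$.

\begin{proof}
Let $z_i$ be the center of $U_i$. Let $\hat P$ be the union of $P$, the points $z_i$, and the cones with vertex $z_i$ over $P\cap\partial U_i$. By transversality, $\dim\hat P\le k$. Extend $e|_{\partial B}$ conically to a PL homeomorphism of $B$ onto $B'$, and apply Lemma~\ref{unknot} to its restriction to $\hat P$ and to $e|_{\hat P}$. This gives a PL homeomorphism $\Phi:B\to B'$ equal to $e$ on $\partial B\cup\hat P$. The rest is the usual argument for uniqueness of regular neighborhoods.

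First we correct $\Phi$ near the points $z_i$. Choose triangulations of $B$ and $B'$ in which $\Phi$ is simplicial, $\hat P$ is a subcomplex, and the $z_i$ are vertices. We may assume that the star of $z_i$ lies in $\inter U_i$ and that the gauge of $U_i$ is affine on its simplices, and that the same holds for $g_i(z_i)$ and $g_i(U_i)$. Fix $t>0$ so small that $tU_i$ and $g_i(tU_i)$ lie in the open stars.

In every simplex $\sigma$ of positive dimension with vertex $z_i$ choose an interior point on $\partial(tU_i)$, and in $\Phi(\sigma)$ choose an interior point on $g_i(\partial(tU_i))$. If $\sigma\subset\hat P$, then $\Phi=g_i$ on $\sigma$, and we let the two points correspond under $\Phi$. In all other simplices take the barycenters. These points define derived subdivisions of $B$ and $B'$ and a simplicial isomorphism $\Phi'$ between them. We have $\Phi'=\Phi=e$ on $\partial B\cup\hat P$, and $\Phi'(tU_i)=g_i(tU_i)$.

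Next we enlarge $tU_i$ to $U_i$. Take slightly larger concentric boxes $U_i^+\subset\inter B$, as in the definition of transversality. We may assume that they are disjoint, that their images $g_i(U_i^+)$ are disjoint and lie in $\inter B'$, that $e=g_i$ on $\hat P\cap U_i^+$, and that $e(\hat P\setminus U_i^+)$ misses $g_i(U_i^+)$. By transversality, there is a PL homeomorphism of $U_i^+$ onto $2U_i$ that fixes $U_i$ and carries $\hat P\cap U_i^+$ onto a cone with vertex $z_i$. Cutting this cone at the levels $1$ and $t$ of the gauge gives two isomorphic cell decompositions. Hence there is a PL homeomorphism $r_i$ of $U_i^+$ that fixes $\partial U_i^+$, maps $\hat P\cap U_i^+$ onto itself, and maps $U_i$ onto $tU_i$.

Let $r$ equal $r_i$ on $U_i^+$, let $r'$ equal $g_i\circ r_i\circ g_i^{-1}$ on $g_i(U_i^+)$, and let both be the identity elsewhere. Then $\varphi=(r')^{-1}\circ\Phi'\circ r$ has the required properties.
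\end{proof}

We now describe the squeezing in a single $n$-dimensional simplex $\Delta$. Divide its vertices into two nonempty groups, the first of which has at least $k+1$ elements. The groups span opposite faces $\Delta'$ and $\Delta''$. Let $s(x)$ be the sum of the barycentric coordinates of $x$ that belong to the first group. If $0<s<1$, then in a unique way
$$x=sa+(1-s)b,\qquad a=a(x)\in\Delta',\quad b=b(x)\in\Delta''.$$
Given affine functions $\tau:\Delta''\to(0,1]$ and $\eta:\Delta''\to(0,1/2]$, which we always evaluate at $b(x)$, put $\theta_0=1-\tau(1-\eta)$ and
\begin{equation}\label{h}
h(x)=\theta a+(1-\theta)b,\qquad
\theta=\begin{cases}\theta_0\,s/\eta&\text{if }s\le\eta,\\ 1-\tau(1-s)&\text{if }s\ge\eta.\end{cases}
\end{equation}
On $\Delta'\cup\Delta''$ let $h$ be the identity. On the set $\{s\ge\eta\}$ the mapping $h$ coincides with
$$h^0=a+\tau(1-s)(b-a),$$
which is defined on $\{s>0\}$ and does not depend on $\eta$.

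\begin{lemma}\label{squeeze}
The following statements hold with constants that depend only on the similarity type of $\Delta$ and, in {\rm(b)}, on $q$.
\begin{itemize}
\item[(a)] $h$ is a bi-Lipschitz homeomorphism of $\Delta$ that preserves every face. Its restriction to a face depends only on the values of $\tau$ and $\eta$ at the vertices of that face. It is the identity there if these values of $\tau$ equal $1$.
\item[(b)] $|Da|+|Dh^0|+|Dh|\le c/s$, and $\int_\Delta s^{-q}\le c|\Delta|$ for $1\le q<k+1$.
\item[(c)] $|Dh^{-1}(y)|\le c\,\big(\max\{1-s(y),\min\tau\}\big)^{-2}$. In particular, this bound does not depend on $\eta$.
\item[(d)] Let $F:\Delta\to\R^n$ be PL and $1\le q<k+1$. As $\max\tau\to0$, we have $F\circ h^0\to F\circ a$ uniformly and $D(F\circ h^0)\to D(F\circ a)$ in $L^q(\Delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $\diam\Delta=1$. Then $|Ds|\le c$, $|Da|\le c/s$ and $|Db|\le c/(1-s)$. The gradients of $\tau$ and $\eta$ on $\Delta''$ are bounded by $c\max\tau$ and $c$, respectively. The mapping $h$ is an increasing homeomorphism of every segment $[b,a]$, so (a) follows from the formula and the bounds below.

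Differentiating $h^0-a=\tau(1-s)(b-a)$ gives
\begin{equation}\label{h0}
|h^0-a|\le\max\tau,\qquad |Dh^0-Da|\le c\,\frac{\max\tau}{s}.
\end{equation}
On $\{s\le\eta\}$ we have $|Db|\le c$ and $\theta=ms$, where $m=\theta_0/\eta\le1/\eta$ and $|Dm|\le c/\eta^2$. Hence $|D\theta|\le c/\eta$ and $\theta|Da|\le c/\eta$, so $|Dh|\le c/\eta\le c/s$. If the first group has $j\ge k+1$ vertices, then the distribution of $s$ on $\Delta$ has density proportional to $s^{j-1}(1-s)^{n-j}$. This proves (b).

For (c), write $y=\theta a+(1-\theta)b$ and $h^{-1}(y)=\sigma a+(1-\sigma)b$, and put $\mu=\max\{1-\theta,\tau\}$. Since $\sigma\le\theta$, we have $\sigma|Da(y)|\le c$.

If $\theta\ge\theta_0$, then $\mu=\tau$ and $\sigma=1-(1-\theta)/\tau$. Hence $|D\sigma|\le c/\tau^2$ and $(1-\sigma)|Db(y)|\le c/\tau$.

If $\theta\le\theta_0$, then $1-\theta\ge\tau/2$, so $|Db(y)|\le c/\mu$. Here $\sigma=\theta\eta/\theta_0$ and $\eta\le\theta_0$. The gradient of $\eta/\theta_0$ on $\Delta''$ is at most $c/\theta_0$, and therefore $|D\sigma|\le c/\mu$. In both cases $|Dh^{-1}(y)|\le c/\mu^2$.

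For (d), subdivide $\Delta$ so that $F$ is affine on simplices. For almost every $x$ the point $a(x)$ lies in the interior of a top dimensional simplex $\kappa$ of the induced subdivision of $\Delta'$. If $\max\tau$ is small, depending on $x$, then every simplex containing $h^0(x)$ contains $\kappa$. Let $M$ be the linear part of $F$ on such an $n$-simplex. The range of $Da(x)$ is parallel to $\kappa$, so $M\,Da(x)=D(F\circ a)(x)$. Thus
$$|D(F\circ h^0)(x)-D(F\circ a)(x)|\le\Lip(F)\,|Dh^0(x)-Da(x)|.$$
By \eqref{h0}, the derivatives converge a.e.\ along every sequence of functions $\tau$ with $\max\tau\to0$. They are dominated by $c\Lip(F)/s\in L^q(\Delta)$. Uniform convergence follows from \eqref{h0}.
\end{proof}

\begin{lemma}\label{remove}
Let $K\subset\inter Q$ be compact and $1\le q<\infty$. Let $f:Q\to\R^n$ be continuous, and locally Lipschitz on $Q\setminus K$ with $Df\in L^q(Q\setminus K)$. If $f$ agrees on $K$ with a Lipschitz mapping $g:Q\to\R^n$, then $f\in W^{1,q}(Q,\R^n)$ and $Df=Dg$ a.e.\ on $K$.
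\end{lemma}

\begin{proof}
Let $w$ be a component of $f-g$. For $t>0$ the function $(|w|-t)_+\operatorname{sgn}w$ vanishes near $K$, so it is Lipschitz. Its gradient equals $Dw$ on $\{|w|>t\}$ and zero elsewhere. As $t\to0$, these functions converge to $w$ in $W^{1,q}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:prop}

Let $\delta$ be a negative power of $2$, so small that $L$ is a union of cubes of the grid of mesh $\delta$. We construct $K$ and $f$ for every such $\delta$, and at the end we take $\delta$ small. Constants denoted by $c$ depend only on $n$ and $p$. Constants denoted by $c_g$ may also depend on $g$ and $L$, but not on $\delta$. If $L$ is empty, the sets $K$, $N$ and $X^*$ below are empty.

\medskip\noindent
{\sc Step 1.} \emph{The skeleton outside $L$.}
Let $T_\delta$ be the barycentric subdivision of the grid. The set $L\cup\partial Q$ is a full subcomplex of $T_\delta$, and we call the vertices outside it free. Let $X_o$ be the union of those simplices of $T_\delta$ that have dimension at most $k$ and are not contained in $L$.

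Put $e=g$ at the vertices that are not free. Going through the free vertices $v$ one at a time, choose
$$e(v)\in\inter Q,\qquad |e(v)-g(v)|<\delta^2.$$
We require that $e(v)$ lie outside the affine span of any $2k+1$ or fewer points taken from the values chosen before and from the points $g(z)$, where $z\in L\cup\partial Q$ has dyadic coordinates. This excludes only a set of measure zero. Extend $e$ affinely over the simplices of $X_o$. The set $e(X_o)$ is compact and has measure zero.

\medskip\noindent
{\sc Step 2.} \emph{The Cantor set and the triangulation.}
The set
$$O=\{x\in L:\ \dist(x,\partial L)>4\sqrt n\,\delta,\ \ g(x)\notin e(X_o)\}$$
is open, and $|L\setminus O|\le c_g\delta$. Choose a compact set $K\subset O$ that is contained in a product of nowhere dense compact subsets of $\R$ and satisfies $|O\setminus K|<\delta$. Then
\begin{equation}\label{LK}
|L\setminus K|\le c_g\delta.
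\end{equation}

Consider the maximal dyadic cubes $D\subset Q$ of side at most $\delta$ such that $3D\cap K=\emptyset$. They form a locally finite cover of $Q\setminus K$, their sides tend to zero as they approach $K$, and the sides of touching cubes differ at most by a factor of $2$.

Triangulate $Q\setminus K$ in the usual way. Proceeding by increasing dimension, take each face of these cubes that is not divided by faces of smaller cubes, and cone its already triangulated boundary from its center. The resulting triangulation $T$ has dyadic vertices, and its simplices belong to finitely many similarity types that depend only on $n$. On the cubes of the grid not contained in $L$ it coincides with $T_\delta$.

Let $X$ be the $k$-skeleton of $T$, so that $X=X_o\cup(X\cap L)$. Put $Z=X\cup\partial Q$, and let $T'$ be the barycentric subdivision of $T$.

Let $N$ be the union of $K$ and all the cubes $D$ of side less than some fixed number, which we take so small that $N\subset O$. Then $N$ is a compact neighborhood of $K$ that contains all but finitely many simplices of $T'$. Let $X^*$ be the union of those simplices of $T'$ in $N$ whose vertices are barycenters of simplices of $T$ of dimensions $k+1,\dots,2k+1$. It has dimension at most $k$ and is disjoint from $Z$.

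Extend $e$ to $Z\cup X^*\cup K$ by putting $e=g$ on $\partial Q\cup(X\cap L)\cup X^*\cup K$. This mapping is injective. On $X$ this follows from Lemma~\ref{gp}. Indeed, in an affine dependence that involved free vertices, the one chosen last would lie in the span of the other vertices, contrary to Step~1. Further, $e$ maps all points outside $\partial Q$ into $\inter Q$. Finally, $X^*\cup K\subset O$, the set $g(O)$ misses $e(X_o)$, and $g$ is injective on $L$.

\medskip\noindent
{\sc Step 3.} \emph{There is a homeomorphism $\varphi$ of $Q$ that extends $e$ and is locally PL on $Q\setminus K$.}

By the choice of $K$, there are finite families $\mathcal U_1,\mathcal U_2,\dots$ of boxes in $O$ with the following properties. The boxes of $\mathcal U_j$ are pairwise disjoint, have diameter less than $1/j$, meet $K$, and their interiors cover $K$. Each box of $\mathcal U_{j+1}$ lies in the interior of a box of $\mathcal U_j$. All the boxes are transversal to $X\cup X^*$.

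Apply Lemma~\ref{boxes} with $B=B'=Q$, the boxes of $\mathcal U_1$, and the part of $X\cup X^*$ outside their interiors as $P$. The embedding is $e$ on $\partial Q\cup P$ and $g$ on the boxes. We keep the resulting homeomorphism $\varphi$ outside the interiors of the boxes. It maps $\partial U$ onto $\partial g(U)$ for each $U\in\mathcal U_1$.

Suppose that $\varphi$ has been defined outside the interiors of the boxes of $\mathcal U_j$, and let $B\in\mathcal U_j$. Apply Lemma~\ref{boxes} with $B'=g(B)$, the boxes of $\mathcal U_{j+1}$ contained in $B$, and the part of $(X\cup X^*)\cap B$ outside their interiors as $P$. The embedding is $\varphi$ on $\partial B$, and $g$ on $P$ and on the boxes. The two prescriptions agree on $P\cap\partial B$. This extends $\varphi$ to the complement of the interiors of the boxes of $\mathcal U_{j+1}$.

In this way we obtain a locally PL bijection of $Q\setminus K$ onto $Q\setminus g(K)$. Put $\varphi=g$ on $K$. Then $\varphi(U)=g(U)$ for every box $U$ of every family, so $\varphi$ is continuous at the points of $K$. Hence it is a homeomorphism of $Q$.

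\medskip\noindent
{\sc Step 4.} \emph{The two squeezings.}
In each $n$-simplex $\Delta$ of $T'$ take the vertices that lie in $Z$ as the first group. There are at least $k+1$ of them, the barycenter of the $n$-simplex of $T$ containing $\Delta$ is not among them, and $\Delta'=\Delta\cap Z$. Given values of $\tau$ and $\eta$ at the vertices outside $Z$, formula \eqref{h} defines a locally bi-Lipschitz homeomorphism $h$ of $Q\setminus K$. It preserves every simplex, so it extends by the identity on $K$ to a homeomorphism of $Q$. It fixes $\partial Q$. Note that $s=0$ on $X^*$.

In each $\Delta\subset N$ we use a second splitting, whose first group consists of the $k+1$ vertices in $X^*$. We mark the corresponding objects with a star. Note that $s^*=0$ on $X\cap N$. We take $\tau^*=1$ at the vertices on $\partial N$. Then $h^*$ is a homeomorphism of $N$ that fixes $\partial N$ and $K$. Let $H$ equal $g\circ h^*\circ g^{-1}$ on $g(N)$, where $g^{-1}$ is the inverse of $g|_L$, and let $H$ be the identity elsewhere. We define
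\begin{equation}\label{f}
f=H^{-1}\circ\varphi\circ h.
\end{equation}
For any choice of the parameters, $f$ is a homeomorphism of $Q$. It fixes $\partial Q$, equals $g$ on $K$, and is locally bi-Lipschitz on $Q\setminus K$.

Consider the relatively open subsets of $Q$
$$G=\{x\in Q\setminus K:\ s<1/2\},\qquad
G^*=Q\setminus g\big(K\cup\{x\in N\setminus K:\ s^*\ge1/2\}\big).$$
They contain $X^*$ and $e(Z)$, respectively. By Lemma~\ref{squeeze}(c), for all values of the parameters,
\begin{equation}\label{G}
|Dh^{-1}|\le c\ \text{ a.e.\ on }G,\qquad |DH^{-1}|\le c_g\ \text{ a.e.\ on }G^*.
\end{equation}

\medskip\noindent
{\sc Step 5.} \emph{Choice of the parameters.}
Enumerate the $n$-simplices $\Delta$ of $T'$ and choose exponents $q_\Delta\in[p,k+1)$ that tend to $k+1$. Call a function $R\ge0$ \emph{small on $\Delta$} if
$$\int_\Delta R^{q_\Delta}\le\delta^{q_\Delta}|\Delta|.$$
The same inequality then holds for every smaller exponent. Each vertex belongs to finitely many simplices. We may therefore require, for all $\Delta$ at once, that a parameter be sufficiently small at the vertices of $\Delta$.

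We have $\varphi\circ a=e\circ a$. If $\Delta\not\subset L$, then $e(\Delta')$ lies in $e(X_o)\cup g(\partial L)\cup\partial Q$, so it misses $g(N)$. By Lemma~\ref{squeeze}(d) we can choose $\tau$ so that, for every $\Delta$,
\begin{itemize}
\item[(i)] $|D(\varphi\circ h^0)-D(e\circ a)|$ is small on $\Delta$, and $|\varphi\circ h^0-e\circ a|\le\delta$,
\item[(ii)] $\varphi\circ h^0$ takes values in $G^*$, and outside $g(N)$ if $\Delta\not\subset L$.
\end{itemize}

Call $\Delta$ \emph{inner} if it lies in $N$ and does not meet $\partial N$. All but finitely many simplices are inner. The mapping $\psi=\varphi^{-1}\circ g$ is PL on each of them and is the identity on $X^*$. Again by Lemma~\ref{squeeze}(d), we can choose $\tau^*$ so that, for every inner $\Delta$,
\begin{itemize}
\item[(iii)] $|D(\psi\circ h^{*0})-Da^*|$ is small on $\Delta$, and $\psi\circ h^{*0}$ takes values in $G$.
\end{itemize}

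Now $\tau$ and $\tau^*$ are fixed. By Lemma~\ref{squeeze}(c), the derivative of $H^{-1}\circ\varphi$ on a given $\Delta$ is bounded by a number $M_\Delta$ that does not depend on $\eta^*$. Hence $|Df|\le cM_\Delta/s$ on $\Delta$, and the right side belongs to $L^{q_\Delta}(\Delta)$. We can thus choose $\eta\le\delta$ so that, whatever $\eta^*$ is,
\begin{itemize}
\item[(iv)] $|Df|\,\chi_{\{s\le\eta\}}$ is small on every $\Delta$.
\end{itemize}
On $N$ we have $f^{-1}\circ g=h^{-1}\circ\psi\circ h^*$. The same argument lets us choose $\eta^*$ so that
\begin{itemize}
\item[(v)] $|D(f^{-1}\circ g)|\,\chi_{\{s^*\le\eta^*\}}$ is small on every inner $\Delta$.
\end{itemize}

\medskip\noindent
{\sc Step 6.} \emph{Estimates.}
Let $\ell(x)$ be the Lipschitz constant of $g$ on the cube of the grid that contains $x$. On the face $\Delta'$ the mapping $e$ either equals $g$, or it is the restriction of an affine mapping of a simplex of $T_\delta$ that differs from $g$ by less than $\delta^2$ at the vertices. In both cases
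$$|D(e\circ a)|\le c\,\frac{\ell+\delta}{s}\quad\text{on }\Delta.$$
On $\{s\ge\eta\}$ we have $f=H^{-1}\circ\varphi\circ h^0$. Thus (i), (ii), (iv) and \eqref{G} give a function $R$, small on every $\Delta$, such that
\begin{equation}\label{Df}
|Df|\le
\begin{cases}
c\,\big((\ell+\delta)/s+R\big)&\text{on }\Delta\not\subset L,\\
c_g\,(1/s+R)&\text{on }\Delta\subset L.
\end{cases}
\end{equation}
In the same way (iii), (v) and \eqref{G} give
\begin{equation}\label{Dfinv}
|D(f^{-1}\circ g)|\le c\,(1/s^*+R^*)\quad\text{on every inner }\Delta,
\end{equation}
with $R^*$ small on $\Delta$.

Let $q<k+1=[n/2]$. All but finitely many $\Delta$ are inner and satisfy $q_\Delta\ge q$. On the remaining ones $f$ and $f^{-1}\circ g$, where defined, are Lipschitz. By \eqref{Df}, \eqref{Dfinv} and Lemma~\ref{squeeze}(b), we have $Df\in L^q(Q\setminus K)$ and $Df^{-1}\in L^q(Q\setminus g(K))$. On $K$ and on $g(K)$, respectively, $f$ and $f^{-1}$ agree with Lipschitz mappings. Lemma~\ref{remove} now proves (c).

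The set $L\setminus K$ is a union of simplices of $T'$. Hence \eqref{LK} and \eqref{Df} imply, for every measurable $A\subset Q$,
\begin{equation}\label{energy}
\int_{A\setminus K}|Df|^p\le c\int_{A\setminus L}(\ell+\delta)^ps^{-p}+c_g\delta.
\end{equation}
Outside $L$ we have $s(x)\ge s_0(x/\delta)$. Here $s_0$ is the periodic function defined like $s$, for the barycentric subdivision of the unit grid and its $k$-skeleton. As $\delta\to0$, the functions $s_0(x/\delta)^{-p}$ converge weakly in $L^1(Q)$ to their mean value, which is at most $c$. Since $g$ is piecewise affine, $\ell=|Dg|$ except on cubes of the grid of total volume at most $c_g\delta$, and these contribute at most $c_g\delta$ to the integral. Therefore the upper limit of the right side of \eqref{energy}, as $\delta\to0$, is at most $c\int_{A\setminus L}|Dg|^p$. This proves (b) for small $\delta$.

Finally, $H$ moves points by at most $c_g\delta$, and $|e\circ a-g|\le c_g\delta$. By (i), $|f-g|\le c_g\delta$ on $\{s\ge\eta\}$. The set $\{s\le\eta\}$ has measure at most $c\delta$, and both mappings take values in $Q$. Together with \eqref{LK}, this proves (a) for small $\delta$.
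\qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:thm}

We first reduce Theorem~\ref{thm:general} to the piecewise affine case.

\begin{lemma}\label{reduce}
Let $u$, $E$ and $E_1$ be as in Theorem~\ref{thm:general}, and let $\omega>0$. Then there are $g$ and $L$ as in Proposition~\ref{prop:main} and a $C^1$-diffeomorphism $\Theta$ of $Q$, equal to the identity on $\partial Q$, such that
$$\|g-u\|_{W^{1,p}}<\omega,\qquad\|\Theta-\id\|_{C^1}<\omega,\qquad|E\setminus L|<\omega,$$
and $\Theta\circ g=u$ on a set $F\subset E_1\cap L$ with $|E_1\setminus F|<\omega$.
\end{lemma}

\begin{proof}
In this proof ``small'' means as small as we wish. Each approximation is made after the previous ones have been fixed.

\smallskip\noindent
{\sc Step 1.} \emph{A $C^1$ approximation.}
Let $\Pi_t$ be the nearest point projection of $\R^n$ onto $[t,1-t]^n$, and put $u_t=\Pi_t\circ u+\id-\Pi_t$. Then $u_t-\id\in W_0^{1,p}$, and $u_t\to u$ in $W^{1,p}$ as $t\to0^+$. On $(t,1-t)^n$ the mapping $u_t$ takes values in $\inter Q$, and its Jacobian vanishes a.e.\ where that of $u$ does. Since $J_u=0$ a.e.\ on $u^{-1}(\partial Q)$, we have $u_t=u$ on $E_1$ outside a set whose measure tends to zero with $t$.

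Fix a small $t$. Cut off $u_t-\id$ near $\partial Q$ and apply the Lusin type theorem for Sobolev functions \cite[Theorem~6.15]{EG}. We obtain a $C^1$ mapping $w$, equal to the identity near $\partial Q$, that is close to $u$ in $W^{1,p}$ and agrees with $u_t$, together with its derivative, outside a set of small measure. Hence there are compact sets $K_1\subset E_1$ and $K_0\subset E\setminus E_1$ in $\inter Q$ that miss only small parts of $E_1$ and $E\setminus E_1$, and such that
$$w=u\text{ and }J_w\ne0\text{ on }K_1,\qquad J_w=0\text{ on }K_0,\qquad w(K_0\cup K_1)\subset\inter Q.$$
By the area formula, $w(K_0)$ has measure zero, and so has its preimage in $K_1$. Removing a set of small measure from $K_1$, we may assume that $w(K_0)\cap w(K_1)=\emptyset$.

\smallskip
We shall use the following elementary operation twice. Let $w$ be of class $C^1$, let $S\subset\inter Q$ be compact, and let $\sigma>0$ be a small dyadic number. For each dyadic cube $D$ of side $r$ that meets $S$, put $D'=(1-\sigma)D$. Let $a_D$ be an affine mapping that differs on $D$ by at most $r^2$ from the tangent mapping of $w$ at some point of $D\cap S$. Using cutoff functions, change $w$ inside the cubes $D$ so that it equals $a_D$ on $D'$. For fixed $\sigma$, the new mapping tends to $w$ in $C^1$ as $r\to0$. The disjoint cubes $D'$ cover $S$ up to a set of measure at most $n\sigma$.

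\smallskip\noindent
{\sc Step 2.} \emph{The set where the Jacobian vanishes.}
Perform the operation with $S=K_0$. The tangent mappings are singular, so we can choose the $a_D$ of rank $n-1$, with pairwise different image hyperplanes. For small $r$ the cubes $D$ miss $K_1$, and the sets $a_D(D')$ lie in $\inter Q\setminus w(K_1)$.

The points of $D'$ that $a_D$ maps into one of the other hyperplanes form a set of measure zero. Choose compact sets $F_D\subset D'$ that avoid these points and whose union misses only a small part of $\bigcup D'$. The sets $a_D(F_D)$ and $w(K_1)$ are compact, pairwise disjoint and contained in $\inter Q$. This remains true if we replace the $a_D$ by sufficiently close invertible affine mappings.

We obtain a $C^1$ mapping $w_1$, close to $w$, and a compact set $K'=K_1\cup\bigcup F_D$ that covers $E$ up to a set of small measure. The mapping $w_1$ is injective on $K'$ and has nonzero Jacobian there. Moreover, $w_1(K')\subset\inter Q$ and $w_1=u$ on $K_1$. By compactness, $w_1$ maps some open neighborhood $V\subset\inter Q$ of $K'$ diffeomorphically onto an open subset of $\inter Q$.

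\smallskip\noindent
{\sc Step 3.} \emph{The piecewise affine mapping.}
Perform the operation for $w_1$ with $S=K'$. Denote the result by $w_2$, and let $L$ be the union of the cubes $D'$. For small $r$ the difference $w_2-w_1$ is supported in a fixed compact subset of $V$. Define
$$\Theta_0=\id+(w_2-w_1)\circ(w_1|_V)^{-1}\ \text{ on }w_1(V),\qquad\Theta_0=\id\ \text{ elsewhere}.$$
As $r\to0$, we have $\Theta_0\to\id$ in $C^1$. So for small $r$ this mapping is a diffeomorphism of $Q$, and its inverse $\Theta$ is close to the identity in $C^1$. On $V$ we have $w_2=\Theta_0\circ w_1$. Hence $w_2$ is injective on $L$, $w_2(L)\subset\inter Q$, and $\Theta\circ w_2=u$ on $F=K_1\cap L$.

Let $g$ be the affine interpolation of $w_2$ on the barycentric subdivision of a fine dyadic grid, followed by the projection $\Pi_0$ onto $Q$. Then $g=w_2$ on $L$ and $g=\id$ on $\partial Q$. Composition with $\Pi_0$ is continuous on $W^{1,p}$ and $\Pi_0\circ u=u$, so $g$ is close to $u$.
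\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For $0<\omega<1$ take $g$, $L$, $\Theta$ and $F$ from Lemma~\ref{reduce}. Let $K$ and $f_0$ be given by Proposition~\ref{prop:main}, with $\omega$ in place of $\eps$. Put $f=\Theta\circ f_0$. We write $o(1)$ for quantities that tend to zero with $\omega$.

The norms $\|Df_0\|_{L^p}$ are bounded independently of $\omega$, so $\|f-f_0\|_{W^{1,p}}=o(1)$. Also $\|f_0-u\|_{L^p}=o(1)$. Since $|E\setminus L|<\omega$ and $g$ is close to $u$,
$$\int_{E\setminus K}|Df_0|^p\le c\int_{E\setminus L}|Dg|^p+\omega=o(1).$$
Further, $|E\setminus K|<2\omega$, and $Df_0=Dg$ a.e.\ on $K$. It follows that $\int_E|Df_0-Du|^p=o(1)$, which gives (a). In the same way
$$\int_{Q\setminus E}|Df_0|^p\le c\int_{Q\setminus E}|Dg|^p+\omega\le c\int_{Q\setminus E}|Du|^p+o(1),$$
which gives (b). We have $f=u$ on $F\cap K$ and $|E_1\setminus(F\cap K)|<2\omega$, which gives (c). The Sobolev regularity in (d) follows from Proposition~\ref{prop:main}(c). Finally, $f$ is bi-Lipschitz on $K$ and locally bi-Lipschitz on $Q\setminus K$, so $f$ and $f^{-1}$ preserve sets of measure zero.
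\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $u$ satisfies \eqref{CN}, apply Theorem~\ref{thm:general} with $E=Q\setminus S$.

Conversely, let $f_j\in\Hom^p$ converge to $u$ in $W^{1,p}$. Passing to a subsequence, we may assume that $f_j\to u$ and $Df_j\to Du$ a.e. Up to a set of measure zero, $Q$ is an increasing union of compact sets $F_i$ on which $u$ is Lipschitz and $f_j\to u$ uniformly. Let $\mathcal N_i(y)$ be the number of points in $F_i\cap u^{-1}(y)$. By the area formula \cite{Haj}, Fatou's lemma and the injectivity of $f_j$,
$$\int_{u(F_i)}\mathcal N_i=\int_{F_i}|J_u|\le\liminf_{j\to\infty}\int_{F_i}|J_{f_j}|\le\liminf_{j\to\infty}|f_j(F_i)|\le|u(F_i)|.$$
The last inequality holds because every neighborhood of the compact set $u(F_i)$ contains $f_j(F_i)$ for large $j$. Thus $\mathcal N_i\le1$ a.e.

The set $Y$ of points with more than one preimage in $\bigcup_iF_i$ therefore has measure zero. By the area formula, $J_u=0$ a.e.\ on $u^{-1}(Y)$. Hence $u$ is injective on $\bigcup_iF_i\setminus u^{-1}(Y)$, and this set contains almost all of $\{J_u\ne0\}$.
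\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lusin}]
By \cite[3.1.8 and 3.1.16]{Fed}, $\Phi$ is Lipschitz on a compact set $E\subset\inter Q$ with $|Q\setminus E|<\eps/2$. Extend $\Phi|_E$ and $\id|_{\partial Q}$ to a Lipschitz mapping $u:Q\to Q$. Then $u$ is injective on $E$, and $J_u\ne0$ a.e.\ on $E$. The first claim follows from Theorem~\ref{thm:general}(c),(d), with $p=1$.

For the second claim we use \cite[Theorem~1.4]{GGH}. It states that for every measurable $T:Q\to GL(n)$ with $\int_Q|\det T|=1$ there is a homeomorphism $\Phi$ of $Q$ whose approximate derivative exists and equals $T$ a.e. The derivative of $f$ agrees with that of $\Phi$ a.e.\ on $\{f=\Phi\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
(a) Necessity is proved as in Theorem~\ref{thm:main}. For sufficiency we may assume that $u$ is bounded, because truncating the components preserves \eqref{CN}. Extend $u$ to a Sobolev mapping of a large cube into itself with identity boundary values. After rescaling, apply Theorem~\ref{thm:general} with $E=\Omega\setminus S$, and extend the homeomorphisms by the identity to $\R^n$.

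(b) Regard $u\in W^{1,p}((0,1)^m,\R^n)$ as a mapping on $(0,1)^n$ that does not depend on the last $n-m$ variables. Its Jacobian vanishes, so by (a) it is a limit of homeomorphisms. By Fubini's theorem, a subsequence converges to $u$ in $W^{1,p}$ on almost every slice $(0,1)^m\times\{t\}$.

(c) Theorem~\ref{thm:general} with $E=\emptyset$ gives a sequence that is bounded in $W^{1,p}$ and converges to $u$ in $L^p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bethuel} F.~Bethuel, The approximation problem for Sobolev maps between two manifolds. \emph{Acta Math.} 167 (1991), 153--206.

\bibitem{BK} R.~H.~Bing, J.~M.~Kister, Taming complexes in hyperplanes. \emph{Duke Math. J.} 31 (1964), 491--511.

\bibitem{BHZ} O.~Bouchala, S.~Hencl, Z.~Zhu, Weak limits of Sobolev homeomorphisms are one to one. arXiv:2409.01260.

\bibitem{CDoH} D.~Campbell, A.~Dole\v zalov\'a, S.~Hencl, Mission $p<n-1$: Possible -- nonlinear elasticity beyond conventional limits. arXiv:2506.07543.

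\bibitem{CDH} D.~Campbell, L.~D'Onofrio, S.~Hencl, A sense preserving Sobolev homeomorphism with negative Jacobian almost everywhere. arXiv:2003.03214.

\bibitem{CHT} D.~Campbell, S.~Hencl, V.~Tengvall, Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian. \emph{Adv. Math.} 331 (2018), 748--829.

\bibitem{CN} P.~G.~Ciarlet, J.~Ne\v cas, Injectivity and self-contact in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.} 97 (1987), 171--188.

\bibitem{DP} G.~De Philippis, A.~Pratelli, The closure of planar diffeomorphisms in Sobolev spaces. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 181--224.

\bibitem{EG} L.~C.~Evans, R.~F.~Gariepy, \emph{Measure theory and fine properties of functions.} Revised edition, CRC Press, 2015.

\bibitem{Fed} H.~Federer, \emph{Geometric measure theory.} Springer, 1969.

\bibitem{GGH} P.~Goldstein, Z.~Grochulska, P.~Haj\l asz, Constructing diffeomorphisms and homeomorphisms with prescribed derivative. arXiv:2312.13078.

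\bibitem{GH1} P.~Goldstein, P.~Haj\l asz, A measure and orientation preserving homeomorphism with approximate Jacobian equal $-1$ almost everywhere. arXiv:1510.05575.

\bibitem{GH2} P.~Goldstein, P.~Haj\l asz, Modulus of continuity of orientation preserving approximately differentiable homeomorphisms with a.e.\ negative Jacobian. arXiv:1701.04348.

\bibitem{GH3} P.~Goldstein, P.~Haj\l asz, Jacobians of $W^{1,p}$ homeomorphisms, case $p=[n/2]$. arXiv:1812.11888.

\bibitem{Gug} V.~K.~A.~M.~Gugenheim, Piecewise linear isotopy and embedding of elements and spheres, I. \emph{Proc. London Math. Soc.} (3) 3 (1953), 29--53.

\bibitem{Haj} P.~Haj\l asz, Change of variables formula under minimal assumptions. \emph{Colloq. Math.} 64 (1993), 93--101.

\bibitem{HL} F.~Hang, F.~Lin, Topology of Sobolev mappings, II. \emph{Acta Math.} 191 (2003), 55--107.

\bibitem{HKL} R.~Hardt, D.~Kinderlehrer, F.-H.~Lin, Stable defects of minimizers of constrained variational principles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988), 297--322.

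\bibitem{HM} S.~Hencl, J.~Mal\'y, Jacobians of Sobolev homeomorphisms. \emph{Calc. Var. Partial Differential Equations} 38 (2010), 233--242.

\bibitem{HO} S.~Hencl, J.~Onninen, Jacobian of weak limits of Sobolev homeomorphisms. \emph{Adv. Calc. Var.} 11 (2018), 65--73.

\bibitem{HV} S.~Hencl, B.~Vejnar, Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$. \emph{Arch. Ration. Mech. Anal.} 219 (2016), 183--202.

\bibitem{IO} T.~Iwaniec, J.~Onninen, Limits of Sobolev homeomorphisms. \emph{J. Eur. Math. Soc.} 19 (2017), 473--505.

\bibitem{RS} C.~P.~Rourke, B.~J.~Sanderson, \emph{Introduction to piecewise-linear topology.} Springer, 1972.

\bibitem{White} B.~White, Infima of energy functionals in homotopy classes of mappings. \emph{J. Differential Geom.} 23 (1986), 127--142.

\end{thebibliography}

\end{document}
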